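\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Cov}{\mathbf{Cov}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A Subcubic FPRAS for Common Bases of Two Matroids\\
via Restricted Poincar\'e Inequalities and Momentum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
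Counting the common bases of two matroids generalizes computing the permanent of a $0/1$ matrix. The first FPRASes for this problem were found this autumn, by Chen and Liu and by OpenAI. We give an FPRAS that makes $\tO(nr^{3/2}+nr\eps^{-2})$ rank queries for matroids of rank $r$ on $n$ elements. For fixed $\eps$ this is $\tO(n^{5/2})$, and it agrees up to logarithms with Cunningham's classical query bound for finding a single common base.

The algorithm runs a Markov chain on pairs of bases and learns external fields under which the two bases usually coincide. We prove a restricted Poincar\'e inequality showing that one relaxation time suffices to measure the disagreement at every element at once. We also prove a bound on the whole spectrum, which lets a single sample generate many nearly independent ones. The fields are learned by a momentum method whose consecutive iterates are close in relative entropy on average.
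\end{abstract}

\section{Introduction}

Let $M_1$ and $M_2$ be matroids of rank $r$ on a set $E$ of $n$ elements. A \emph{common base} is a set that is a base of both, and we write
\[
 Z=|\mathcal B(M_1)\cap\mathcal B(M_2)|
\]
for the number of common bases. When $M_1$ and $M_2$ are the partition matroids given by the two sides of a bipartite graph, $Z$ is the permanent of its bipartite adjacency matrix. Other choices give rainbow spanning trees, or partitions of a graph into two spanning trees. Edmonds~\cite{Edmonds} showed how to find a common base in polynomial time. Cunningham~\cite{Cunningham} did so with $\tO(nr^{3/2})$ independence queries, and faster search algorithms are now known~\cite{CLSSW}. Computing $Z$ exactly is $\#\mathsf P$-hard~\cite{Valiant}.

For the permanent of a $k\times k$ matrix, Jerrum, Sinclair, and Vigoda~\cite{JSV} gave an FPRAS that learns weights for near-perfect matchings while annealing. Bez\'akov\'a, \v{S}tefankovi\v{c}, Vazirani, and Vigoda~\cite{BSVV} brought its running time down to $\tO(k^7)$. Chen, Vigoda, and Yang~\cite{CVY} reached $\tO(k^6)$ by observing that the learning step needs only a Poincar\'e inequality restricted to the statistics being measured. Chen, Guo, Vigoda, and Yang~\cite{CGVY} then reached $\tO(k^3)$.

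Anari, Liu, Oveis Gharan, and Vinzant~\cite{ALOV} gave an FPRAS for the bases of one matroid. The case of two matroids was settled concurrently by Chen and Liu~\cite{CL} and by OpenAI~\cite{OpenAI}. OpenAI's proof uses learned defect weights and the restricted Poincar\'e inequalities of~\cite{CVY}. Chen and Liu use an integrated Bochner method and choose external fields by convex programming. Both give polynomial bounds. We know of no published bound that is subcubic in $n$, even for perfect matchings in bipartite graphs of bounded degree. Our main theorem gives one for all pairs of matroids.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given rank oracles for two matroids of rank $r$ on $n$ elements and $0<\eps,\delta<1$, approximates $Z$ within a factor $1\pm\eps$ with probability at least $1-\delta$. It makes
\[
 \tO\bigl(nr^{3/2}+nr\eps^{-2}\bigr)\cdot\log(2/\delta)
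\]
rank queries.
\end{theorem}

Throughout, $\tO$ hides powers of $\log(n/\eps)$. The remaining work is $\tO(n)$ real arithmetic operations and random draws per query. It is smaller for partition matroids.

\begin{corollary}\label{cor:per}
The permanent of a $k\times k$ $0/1$ matrix with $m$ nonzero entries can be approximated within a factor $1\pm\eps$, with probability at least $3/4$, in $\tO(mk^{3/2}+mk\eps^{-2})$ operations.
\end{corollary}

To see where the bound comes from, consider a pair $(S,T)$ of bases, one from each matroid, and charge a factor $s$ for each element of $S\setminus T$. A natural exchange chain on such pairs has relaxation time at most $1/s$, whatever external fields are applied. With the right fields and $s\approx1/(nr)$, the two bases coincide with constant probability. Sampling then takes about $nr$ steps, and the real difficulty is to find the fields. We do this in phases. A phase halves an upper bound $G$ on $-\log\Pr[S=T]$, and it uses $s\approx G/(nr)$. It takes $\tO(G)$ gradient steps, during which about $\sqrt G$ elements of $S\setminus T$ are in motion. If each gradient step costs only $\tO(1)$ relaxation times, the phase costs $G\cdot\sqrt G/s\approx nr\sqrt G$.

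Three ingredients make a gradient step this cheap. A restricted Poincar\'e inequality (Theorem~\ref{thm:restricted}) shows that all $n$ coordinates of the gradient can be read off a trajectory of length $\tO(1/s)$. A bound on the trace of the transition semigroup (Theorem~\ref{thm:trace}) shows that the chain forgets a typical starting state in time $\tO(1/s)$, so the measurement does not spoil the sample we carry forward. Finally, momentum keeps consecutive distributions at polylogarithmic divergence on average (Lemma~\ref{lem:div}), even though all fields may move by a constant in one step.

\paragraph{Earlier ideas used.}
Combining a Bochner argument with fields chosen by convex optimization is the approach of Chen and Liu~\cite{CL}, and we claim no novelty for a spectral gap bound by itself. Bochner identities for jump processes go back at least to~\cite{BCDP}, and intertwinings have been used to bound higher eigenvalues of diffusions~\cite{BJ}. Theorem~\ref{thm:restricted}(b) is a version of the correlation bound in~\cite{HSW,BH}. Our optimizer combines online gradient descent~\cite{Zinkevich}, gradient queries at averaged points~\cite{Cutkosky}, and the gradient truncation of Allen-Zhu and Orecchia~\cite{AO}. We prove everything we need from these works.

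\paragraph{Organization.}
Section~\ref{sec:sketch} describes the algorithm and reduces Theorem~\ref{thm:main} to two statements. Section~\ref{sec:poincare} proves the functional inequalities, and Section~\ref{sec:sampling} turns them into sampling routines. Sections~\ref{sec:refine} and~\ref{sec:count} prove the two statements.

\section{Sketch of the Counting Algorithm}\label{sec:sketch}

We may assume $n\ge4$ and $r\ge1$. After running Cunningham's algorithm, we may also assume $Z\ge1$. Let $\Omega=\mathcal B(M_1)\times\mathcal B(M_2)$. For $(S,T)\in\Omega$ and $e\in E$, put
\[
 \varphi_e^+=\one[e\in S\setminus T],\qquad
 \varphi_e^-=\one[e\in T\setminus S],\qquad
 D_e=\varphi_e^+-\varphi_e^-,\qquad
 J=\sum_e\varphi_e^+=\sum_e\varphi_e^- .
\]
We call the elements of $S\triangle T$ \emph{defects}. For \emph{fields} $\theta\in\R^E$ and $0<s\le1/4$, let $\pi_{\theta,s}$ give $(S,T)$ probability proportional to $s^J\e^{\ip\theta D}$, and let $Z(\theta,s)$ be the total weight. Each pair with $S=T$ has weight one. The \emph{excess} is
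\[
 \Gamma(\theta,s)=\log\frac{Z(\theta,s)}{Z}=-\log\pi_{\theta,s}(J=0)\ge0 .
\]
It is increasing in $s$ and convex in $\theta$, with gradient $\E_{\pi_{\theta,s}}D$.

The algorithm always holds a \emph{seed}. This is a state that has the current distribution, conditionally on every estimate and decision made so far. Each subroutine below meets its specification except with probability $\delta_0=(\eps/n)^{C}$, where the constant $C$ is as large as we wish. There are polynomially many calls. We therefore analyze the ideal process in which all specifications hold exactly, and which can be coupled to the real one with negligible probability of disagreement.

The \emph{cost} of a call is its expected number of queries, given the earlier estimates and decisions, and not counting queries made after a failure. If the total cost is at most $Q$ with probability $p$, then at most $100Q$ queries are made with probability at least $p-1/100$. This is Markov's inequality for the process stopped just before its cost would exceed $Q$.

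Let $\Lambda=\lceil C_0\log n\rceil$ for a large constant $C_0$, and put
\[
 s_G=\frac{G}{\Lambda^2nr}.
\]
Constants in $O(\cdot)$ do not depend on $C_0$.

\begin{theorem}[Field refinement]\label{thm:refine}
Let $G$ be an integer with $1\le G\le\Lambda^2r$. Suppose we have $\theta_0$ with $\Gamma(\theta_0,s_G)\le G$, and a seed for $\pi_{\theta_0,s_G}$. There is a procedure that, with probability $1-O(1/\Lambda)$, has cost $\tO(nr\sqrt G)$ and returns $\theta$ with $\Gamma(\theta,s_G)\le G/2$, together with a seed for $\pi_{\theta,s_G}$.
\end{theorem}

\begin{theorem}[Estimation]\label{thm:count}
Given $\theta$ with $\Gamma(\theta,s_1)\le1/2$ and a seed for $\pi_{\theta,s_1}$, we can approximate $Z$ within a factor $1\pm\eps$, with probability at least $9/10$, at cost $\tO(nr\eps^{-2})$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G_0$ be the least power of two that is at least $2r\log n$. Since $|\Omega|\le n^{2r}$, we have $\Gamma(0,s)\le G_0$ for every $s$.

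Every state has probability at least $4^{-r}n^{-2r}$ under $\pi_{0,1/4}$. The chain of Section~\ref{sec:chain} has spectral gap at least $1/4$ there (Theorem~\ref{thm:trace}) and makes $O(n)$ exchanges per unit time. It therefore produces a seed at cost $\tO(nr)$. We lower $s$ to $s_{G_0}\ge1/(\Lambda^2n)$ by $O(\log n)$ applications of Corollary~\ref{cor:short}, each with $\lceil\sqrt r\rceil$ pieces. Since $J\le r$, this costs $\tO(nr^{3/2})$.

Now apply Theorem~\ref{thm:refine} with $G=G_0,G_0/2,\dots,1$. After a successful phase, $\E J\le G$ by Lemma~\ref{lem:defects}(d). Three applications of Corollary~\ref{cor:short} with $\lceil\sqrt G\rceil$ pieces then move the seed from $s_G$ to $s_{G/2}$ at cost $\tO(nr\sqrt G)$. Lowering $s$ does not increase the excess, so the next phase can start.

For large $C_0$, all $O(\log n)$ phases succeed with probability at least $19/20$, at total cost $\tO(nr^{3/2})$. Theorem~\ref{thm:count} then gives the estimate. We abort any run that exceeds its query budget. A run succeeds with probability at least $3/4$, and we output the median of $O(\log(2/\delta))$ runs.
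\end{proof}

\section{Poincar\'e and Restricted Poincar\'e Inequalities}\label{sec:poincare}

\subsection{The Exchange Chain}\label{sec:chain}

We need a slightly larger family of distributions. A \emph{pair model} has parameters $a_e,b_e>0$ and $s_e\in(0,1]$, and gives $(S,T)$ the weight
\[
 \prod_{e\in S}a_e\prod_{e\in T}b_e\prod_{e\in T\setminus S}s_e .
\]
It is \emph{uniform} if all $s_e$ equal one value $s\le1/4$. Thus $\pi_{\theta,s}$ is uniform, with $a_e=1/b_e=\e^{\theta_e}$. Since $s_e^{\varphi_e^-}=s_e^{\varphi_e^+}s_e^{-D_e}$, interchanging the two matroids turns a pair model into a pair model with the same $s_e$.

The continuous-time chain $\cL^+$ has two kinds of moves.
\begin{itemize}
\item Each $e\in S$ rings at rate $1$ if $e\notin T$, and at rate $s_e$ otherwise. Then $S$ is replaced by a base $S-e+e'$, chosen with probability proportional to $a_{e'}$.
\item Each $e\notin T$ rings at rate $1$ if $e\in S$, and at rate $s_e$ otherwise. Then $T$ is replaced by a base $T+e-e'$, chosen with probability proportional to $1/b_{e'}$.
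\end{itemize}
The choice $e'=e$ is allowed. Let $\cL^-$ be the same chain with the matroids interchanged. The algorithm runs $\cL=\cL^++\cL^-$, and only on uniform models. Its total ringing rate is at most $4J+2sn$.

Each exchange takes $O(\log n)$ rank queries. For the first move, order $E$ by independent exponential variables with rates $a_{e'}$, and find by binary search the first element outside the span of $S-e$. For the second, order $T+e$ using the rates $1/b_{e'}$, and find the shortest prefix whose removal leaves an independent set. The last element of this prefix is $e'$.

For the analysis we use one matroid in place of two. A \emph{block model} consists of a matroid $N$ on a set $U$, weights $z_i>0$, a partition of $U$ into blocks of size one or two, and a parameter $s_\beta\in(0,1]$ for each block $\beta$. For $X\subseteq U$ put
\[
 z(X)=\prod_{i\in X}z_i,\qquad w(X)=\prod_{\beta:\,\beta\cap X=\emptyset}s_\beta .
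\]
A base $B$ has weight $\mu(B)=z(B)w(B)$. In the associated chain $L$, each $i\in B$ rings at rate $\kappa_i(B)=w(B-i)/w(B)$. This rate is $1$ if $B$ contains another element of the block $\beta$ of $i$, and $s_\beta$ otherwise. When $i$ rings, $B$ is replaced by a base $B-i+j$ chosen with probability proportional to $z_j$.

The chain $\cL^+$ is the special case $N=M_1\oplus M_2^*$ and $B=S\sqcup(E\setminus T)$. The two copies of $e$ form a block and have weights $a_e$ and $1/b_e$. This block is contained in $B$ when $e\in S\setminus T$, and is disjoint from $B$ when $e\in T\setminus S$.

Let $g$ be a function on bases. For an independent set $A$ of corank one, let $\bar g(A)$ be the $z_j$-weighted average of $g(A+j)$ over the bases $A+j$. For $i\in B$, put $\partial_ig(B)=g(B)-\bar g(B-i)$. Then $-Lg=\sum_{i\in B}\kappa_i\,\partial_ig$, and
\begin{equation}\label{eq:centered}
 \sum_{j:\,A+j\text{ is a base}}z(A+j)\,\partial_jg(A+j)=0 .
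\end{equation}
The chain is reversible for $\mu$, and it is irreducible by basis exchange. Its Dirichlet form is
\begin{equation}\label{eq:dirichlet}
 \cE(g)=\sum_Aw(A)\min_{c\in\R}\sum_jz(A+j)\bigl(g(A+j)-c\bigr)^2
 =\sum_{j\in U}\|\partial_jg\|_{\mu_j}^2 ,
\end{equation}
where $\mu_j(B)=z(B)w(B-j)$ on the bases containing $j$. Up to a constant factor, $\mu_j$ is the block model on the contraction $N/j$, with $j$ removed from its block. Let $L_j$ be the chain of this model, and let $\cE_j$ be its Dirichlet form with respect to $\mu_j$. Loops $j$ are omitted from all sums.

\subsection{A Bochner Inequality}

\begin{lemma}\label{lem:bochner}
In a block model, let $\beta(j)$ be the block of $j$. Every function $g$ satisfies
\[
 \|Lg\|_\mu^2\ \ge\ \sum_{j}\Bigl(s_{\beta(j)}\|\partial_jg\|_{\mu_j}^2+\cE_j(\partial_jg)\Bigr)
 +\sum_{\beta=\{i,j\}}(1-s_\beta)\sum_{B\supseteq\beta}\mu(B)\bigl(\partial_ig(B)+\partial_jg(B)\bigr)^2,
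\]
where the last sum is over blocks of size two.
\end{lemma}

\begin{proof}
In $\|Lg\|_\mu^2$, the product $\partial_ig(B)\,\partial_jg(B)$ has coefficient $\mu(B)\kappa_i\kappa_j$. With $\beta=\beta(i)$, this coefficient equals
\[
\begin{array}{ll}
 s_\beta\mu_i(B) & \text{if } i=j \text{ and } |B\cap\beta|=1,\\
 s_\beta\mu_i(B)+(1-s_\beta)\mu(B) & \text{if } i=j \text{ and } |B\cap\beta|=2,\\
 z(B)w(B-i-j) & \text{if } j\notin\beta,\\
 z(B)w(B-i-j)+(1-s_\beta)\mu(B) & \text{if } i\ne j \text{ and } j\in\beta .
\end{array}
\]
The claimed inequality therefore becomes an identity if $\sum_j\cE_j(\partial_jg)$ is replaced by $\sum_Cz(C)w(C)Q_C$. Here $C$ ranges over independent sets of corank two, and
\[
 Q_C=\sum_{i,j}H_{ij}(g_{ij}-m_i)(g_{ij}-m_j),
\]
with $H_{ij}=z_iz_j\one[C+i+j\text{ is a base}]$, $g_{ij}=g(C+i+j)$ and $m_i=\bar g(C+i)$.

Fix $C$. Adding a constant to $g$ does not change $Q_C$, so assume $\sum H_{ij}g_{ij}=0$. Since $\sum_jH_{ij}(g_{ij}-m_i)=0$ for each $i$, we get $\sum H_{ij}m_i=0$, and expanding gives
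\[
 Q_C=\sum_{i,j}H_{ij}(g_{ij}-m_i-m_j)^2-\sum_{i,j}H_{ij}m_im_j .
\]
We claim that the last sum is at most zero. For each parallel class $P$ of the rank-two matroid $N/C$, put $x_P=\sum_{i\in P}z_i$ and $y_P=\sum_{i\in P}z_im_i$. The condition $\sum H_{ij}m_i=0$ says that $\|x\|_1\sum_Py_P=\ip xy$. Hence $|\sum_Py_P|\le\|y\|_2$, and $\sum H_{ij}m_im_j=(\sum_Py_P)^2-\|y\|_2^2\le0$.

Finally, $g_{ij}-m_i=\partial_jg(C+i+j)$, so
\[
 Q_C\ge\sum_j\min_c\sum_iH_{ij}\bigl(\partial_jg(C+i+j)-c\bigr)^2 .
\]
Multiply by $z(C)w(C)$ and sum over $C$. By \eqref{eq:dirichlet} for the contractions, the right side becomes $\sum_j\cE_j(\partial_jg)$.
\end{proof}

\subsection{The Whole Spectrum}

Dropping the terms $\cE_j$ in Lemma~\ref{lem:bochner} gives a spectral gap. Keeping them shows that there are few small eigenvalues.

\begin{theorem}\label{thm:trace}
Consider a block model with all $s_\beta\ge s$. The spectral gap of $L$ is at least $s$, and $\tr\e^{tL}\le(1-|U|\e^{-st})^{-1}$ whenever $|U|\e^{-st}<1$. The same bounds hold for $\cL$ on a uniform pair model, with $|U|=2n$.
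\end{theorem}

\begin{proof}
Let $\lambda_1\le\lambda_2\le\cdots$ be the positive eigenvalues of $-L$. Let $\nu_1\le\nu_2\le\cdots$ be all the eigenvalues of $\bigoplus_j(-L_j)$ on $\bigoplus_jL^2(\mu_j)$. By \eqref{eq:dirichlet}, the map $\partial:g\mapsto(\partial_jg)_j$ satisfies $\|\partial g\|^2=\cE(g)$. It is thus injective on the span of the eigenfunctions for $\lambda_1,\dots,\lambda_i$. On this span, Lemma~\ref{lem:bochner} gives
\[
 s\|\partial g\|^2+\sum_j\cE_j(\partial_jg)\le\|Lg\|_\mu^2\le\lambda_i\|\partial g\|^2 .
\]
By the min--max principle, $\lambda_i\ge s+\nu_i$. In particular $\lambda_1\ge s$, and
\[
 \tr\e^{tL}\le1+\e^{-st}\sum_j\tr\e^{tL_j}.
\]
The trace bound follows by induction on the rank, since the trace is $1$ in rank zero. Adding $\cL^-$ to $\cL^+$ increases the Dirichlet form, so it does not decrease any eigenvalue of $-\cL^+$.
\end{proof}

\subsection{The Restricted Poincar\'e Inequality}

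From now on, expectations and Dirichlet forms use the normalized measure. For an observable $\varphi$, let $\|\varphi\|_{-1}^2$ be the least constant such that
\[
 \Cov(\varphi,g)^2\le\|\varphi\|_{-1}^2\,\cE(g)\qquad\text{for all }g .
\]
It equals $\cE(g)$ for a solution of $-Lg=\varphi-\E\varphi$. If $\varphi$ is the indicator of an event, then $\|\varphi\|_{-1}^2/\Var\,\varphi$ is the restricted relaxation time of~\cite{CVY} for the partition into that event and its complement. For a stationary trajectory $(X_v)$, the spectral theorem gives
\begin{equation}\label{eq:average}
 \Var\Bigl[\frac1t\int_0^t\varphi(X_v)\,dv\Bigr]\le\frac{2\|\varphi\|_{-1}^2}{t}.
\end{equation}

\begin{theorem}\label{thm:restricted}
Consider a block model with all $s_\beta\ge s$.
\begin{enumerate}[label=(\alph*)]
\item Let $\varphi=\sum_\beta c_\beta\one[\beta\subseteq B]$, where the sum is over blocks of size two with $s_\beta<1$. Then
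\[
 \Var\,\varphi+s\|\varphi\|_{-1}^2\le\sum_\beta\frac{c_\beta^2\Pr[\beta\subseteq B]}{1-s_\beta}.
\]
\item Let $\beta=\{i,j\}$ have $s_\beta=1$. Let $Z_{xy}$ be the total weight of the bases with $\one[i\in B]=x$ and $\one[j\in B]=y$. Then $Z_{11}Z_{00}\le2Z_{10}Z_{01}$.
\end{enumerate}
\end{theorem}

\begin{proof}
For any set $Y\subseteq U$, summing \eqref{eq:centered} with weight $w(A)$ over $A\supseteq Y$ gives
\begin{equation}\label{eq:local}
 \E\bigl[\one[Y\subseteq B]\,(-Lg)\bigr]=\E\Bigl[\one[Y\subseteq B]\sum_{i\in Y}\kappa_i\,\partial_ig\Bigr].
\end{equation}
In both parts we solve $-Lg=\varphi-\E\varphi$. Expanding $\E(Lg+\varphi)^2=(\E\varphi)^2$ yields
\begin{equation}\label{eq:source}
 \Var\,\varphi=2\,\E[\varphi\,(-Lg)]-\E(Lg)^2 .
\end{equation}

(a) For $\beta=\{i,j\}$ write $h_\beta=\partial_ig+\partial_jg$. Both rates equal $1$ when $\beta\subseteq B$. By \eqref{eq:local}, \eqref{eq:source} and Lemma~\ref{lem:bochner},
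\[
 \Var\,\varphi+s\,\cE(g)\le\sum_\beta\E\Bigl[\one[\beta\subseteq B]\bigl(2c_\beta h_\beta-(1-s_\beta)h_\beta^2\bigr)\Bigr].
\]
Now use $2ch-(1-s_\beta)h^2\le c^2/(1-s_\beta)$.

(b) Let $p_i=\Pr[i\in B]$ and $p_j=\Pr[j\in B]$. We may assume both are positive. Take $\varphi=\one[i\in B]/p_i+\one[j\in B]/p_j$. The rates of $i$ and $j$ are always $1$. Keep only the terms $\|\partial_ig\|^2_{\mu_i}$ and $\|\partial_jg\|^2_{\mu_j}$ of Lemma~\ref{lem:bochner}. The same calculation gives $\Var\,\varphi\le1/p_i+1/p_j$, which rearranges to $\Pr[i,j\in B]\le2p_ip_j$. This remains true after multiplying $z_i$ and $z_j$ by any $x>0$. Letting $x\to0$ gives the claim.
\end{proof}

\subsection{Consequences for Defects}

In a pair model, write $p_e^\pm=\E\varphi_e^\pm$ and $q_e=\Pr[e\in S\cap T]$. Note that $\sum_eq_e\le r$. For $A\subseteq E$, let $N_A=\sum_{e\in A}|D_e|$. A \emph{short tilt} on $A$ is a function $\psi=\sum_{e\in A}(c_e^+\varphi_e^++c_e^-\varphi_e^-)$ with $c:=\max|c_e^\pm|\le1/4$.

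\begin{lemma}\label{lem:defects}
Let $\pi$ be a uniform pair model with parameter $s$.
\begin{enumerate}[label=(\alph*)]
\item For the chain $\cL$, we have $\|\varphi_e^\pm\|_{-1}^2\le(p_e^\pm+s)^2/s$.
\item We have $p_e^+p_e^-\le2sq_e$, and hence $\E J\le\frac12\|\E D\|_1+\sqrt{2snr}$.
\item Let $\psi$ be a short tilt on $A$, and let $\pi_v\propto\pi\e^{v\psi}$. For $|v|\le1$,
\[
 \E_{\pi_v}N_A\le\e\,\E_\pi N_A\qquad\text{and}\qquad\Var_{\pi_v}\psi\le4\e c^2\,\E_\pi N_A .
\]
Moreover, every distribution $\rho$ satisfies $\E_\rho N_A\le4\KL(\rho\|\pi)+3\E_\pi N_A$.
\item Fix $\theta$ and let $d(s)=\E_{\pi_{\theta,s}}J$. For $0<s_0\le s\le1/4$,
\[
 d(s)\le\tfrac43\Gamma(\theta,s)\qquad\text{and}\qquad
 \Gamma(\theta,s)\le\Gamma(\theta,s_0)+\tfrac43\,d(s_0)\,s/s_0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Apply Theorem~\ref{thm:restricted}(a) to $\cL^+$, with $p=p_e^+$. It gives
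\[
 s\|\varphi_e^+\|_{-1}^2\le p^2+ps/(1-s)\le(p+s)^2 .
\]
The chain $\cL^-$ gives the bound for $\varphi_e^-$. Passing to $\cL$ only decreases these norms.

(b) Apply Theorem~\ref{thm:restricted}(b) with $s_e$ replaced by $1$. Restoring $s_e=s$ multiplies $Z_{00}$ by $s$, so $p_e^+p_e^-\le2sq_e\Pr[e\notin S\cup T]$. For the second claim, sum $p_e^++p_e^-\le|\E D_e|+2\sqrt{2sq_e}$ over $e$ and use Cauchy--Schwarz.

(c) The measure $\pi_v$ is a pair model with $s_e=s\,\e^{v(c_e^++c_e^-)}\le1/2$. Apply Theorem~\ref{thm:restricted}(a) separately to the $\varphi^+$ terms and the $\varphi^-$ terms. With $f(v)=\E_{\pi_v}N_A$, this gives $\Var_{\pi_v}\psi\le4c^2f(v)$ and $\Var_{\pi_v}N_A\le4f(v)$. Thus $|f'(v)|=|\Cov_{\pi_v}(N_A,\psi)|\le f(v)$, which proves the two displayed bounds.

Taking $\psi=N_A/4$ gives $\log\E_\pi\e^{\psi}=\frac14\int_0^1f\le\frac34f(0)$. The last claim follows from the inequality $\E_\rho\psi\le\KL(\rho\|\pi)+\log\E_\pi\e^\psi$.

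(d) By Theorem~\ref{thm:restricted}(a), $s\,d'(s)=\Var\,J\le d(s)/(1-s)$. So $(1-s)d(s)/s$ is nonincreasing. Both claims follow from $\Gamma(\theta,s)=\int_0^sd(v)\,dv/v$.
\end{proof}

\section{Sampling Consequences}\label{sec:sampling}

All distributions denoted by $\pi$ or $\pi'$ in this section are uniform pair models. Write
\[
 \mathsf c(\pi)=\frac{1+\E_\pi J}{s}+n .
\]
Running $\cL$ from stationarity for time $\tO(1/s)$ has cost $\tO(\mathsf c(\pi))$.

\subsection{Fresh Samples}

\begin{lemma}\label{lem:fresh}
Given a seed for $\pi$, we can draw an independent sample from $\pi$ at cost $\tO(\mathsf c(\pi))$, and keep the seed.
\end{lemma}

\begin{proof}
Run $\cL$ from a copy of the seed $X_0$ for time $t=s^{-1}\log(4n/\delta_0)$. The $\chi^2$-divergence of the law of $(X_0,X_t)$ from $\pi\otimes\pi$ equals $\tr\e^{2t\cL}-1$. By Theorem~\ref{thm:trace}, this is at most $\delta_0^2$.
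\end{proof}

\subsection{Moving the Seed}

Let $\Div(\pi,\pi')=\KL(\pi\|\pi')+\KL(\pi'\|\pi)$. Suppose $\pi'\propto\pi\e^X$, and let $\pi_v\propto\pi\e^{vX}$. Then
\begin{equation}\label{eq:div}
 \Div(\pi,\pi')=\E_{\pi'}X-\E_\pi X=\int_0^1\Var_{\pi_v}X\,dv .
\end{equation}
The next procedure pays for the actual divergence, which it does not need to know in advance.

\begin{lemma}\label{lem:move}
Let $\pi'\propto\pi\e^X$, where $X$ can be evaluated and $\pi'$ has parameter $s'$. Suppose $\Delta=\Div(\pi,\pi')$ is at most polynomial in $n$. A seed for $\pi$ can be converted into a seed for $\pi'$ at cost
\[
 \tO\bigl((1+\Delta)\,(\mathsf c(\pi)+\mathsf c(\pi')+\Delta/s')\bigr).
\]
\end{lemma}

\begin{proof}
Let $Y=\log(\pi'/\pi)=X-\log\E_\pi\e^X$. Since $\E_\pi\e^Y=\E_{\pi'}\e^{-Y}=1$, both $\E_\pi\max(-Y,0)$ and $\E_{\pi'}\max(Y,0)$ are at most $\Delta+1$.

Let $h$ be the median value of $X$ on $O(\log(1/\delta_0))$ fresh samples. Except with negligible probability, both $\pi(X\ge h)$ and $\pi(X\le h)$ are at least $1/4$. Put $W=\log\E_\pi\e^X-h$, a number we do not know. Since $\pi(Y\le-W)\ge1/4$, Markov's inequality gives $W\le4(\Delta+1)$. We can sample from $\rho=\pi(\,\cdot\mid X\ge h)$ by rejection, and $\rho\le4\e^W\pi'$. Let $\rho_t$ be the law at time $t$ of the chain for $\pi'$ started from $\rho$. By the spectral gap, every event $V$ satisfies
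\begin{equation}\label{eq:warm}
 |\rho_t(V)-\pi'(V)|\le2\e^{W/2-s't}\sqrt{\pi'(V)} .
\end{equation}

For $K=1,2,4,\dots$, we perform the following test. Run $O(\log(1/\delta_0))$ independent chains from $\rho$ for time $t=(K+3)/s'$. Accept $K$ if at least half of them end in the set
\[
 V_K=\{X\le h+K\}=\{Y\le K-W\}.
\]
We have $\pi'(V_K)\le\e^{K-W}$. If $W\ge K+3$, then \eqref{eq:warm} gives $\rho_t(V_K)\le3\e^{-3}<1/4$. If $K\ge40(\Delta+1)$, then $W\le K/10$. In that case $\pi'(V_K)\ge35/36$ by Markov's inequality, and \eqref{eq:warm} gives $\rho_t(V_K)\ge3/4$.

So, except with negligible probability, the first accepted $K$ satisfies $W\le K+3$ and $K=O(1+\Delta)$. One more run from $\rho$, of length $(K+3+\log(1/\delta_0))/s'$, gives the new seed by \eqref{eq:warm}.

The chains run for total time $\tO((1+\Delta)/s')$. At all times $\KL(\rho_t\|\pi')\le W+\log4=O(1+\Delta)$. Lemma~\ref{lem:defects}(c) therefore bounds the expected ringing rate by $O(1+\Delta+\E_{\pi'}J+s'n)$.
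\end{proof}

A \emph{short move} changes $\theta$ by at most $1/4$ in each coordinate, or changes $\log s$ by at most $1/4$ while keeping $s\le1/4$.

\begin{corollary}\label{cor:short}
If $\pi'$ is obtained from $\pi$ by a short move, then $\Delta=\Div(\pi,\pi')=O(\E_\pi J)$. For any integer $m\ge1$, the seed can be moved in $m$ pieces at cost $\tO((m+\Delta/m)\,\mathsf c(\pi))$.
\end{corollary}

\begin{proof}
The bound on $\Delta$ follows from \eqref{eq:div} and Lemma~\ref{lem:defects}(c). That lemma also shows that $\mathsf c(\pi_v)=O(\mathsf c(\pi))$ along the move. Apply Lemma~\ref{lem:move} to $m$ equal pieces. By \eqref{eq:div}, their divergences sum to $\Delta/m$.
\end{proof}

\subsection{Heavy and Light Elements}

We separate the elements where one kind of defect clearly dominates. The gradient has a known sign on these elements, and it is small on the rest. Fix $\eta=1/40$.

\begin{lemma}\label{lem:heavy}
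Let $\pi=\pi_{\theta,s}$ with $s\le r/n$, and let $g=\nabla_\theta\Gamma(\theta,s)$. Given a seed, we can compute at cost $\tO(\mathsf c(\pi))$ estimates $\hat p_e^\pm$ and vectors $\sigma\in\{-1,0,1\}^E$ and $\hat g\in\R^E$ with the following properties. Call $e$ \emph{heavy} if $\sigma_e\ne0$, and \emph{light} otherwise. Let $A$ be the set of heavy elements, and put $\ell=\ip g\sigma$.
\begin{enumerate}[label=(\alph*)]
\item $|\hat p_e^\pm-p_e^\pm|\le(p_e^\pm+s)/10$ for all $e$.
\item $\ell=\sum_{e\in A}|g_e|$, \ $\E N_A\le3\ell$, \ and \ $\E J\le\frac32\ell+O(\sqrt{snr})$.
\item $\Gamma(\theta-\eta\sigma,s)\le\Gamma(\theta,s)-\eta\ell/2$.
\item The vector $\hat g$ vanishes on $A$. Given $\sigma$, its mean agrees with $g$ on the light elements, and $\E\|\hat g\|_2^2=O(sr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Average every $\varphi_e^\pm$ along a trajectory of length $800/s$ started from a fresh sample. By \eqref{eq:average}, Lemma~\ref{lem:defects}(a) and Chebyshev's inequality, each average satisfies (a) with probability at least $3/4$. Taking medians over $O(\log(n/\delta_0))$ trajectories gives (a).

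Set $\sigma_e=1$ if $\hat p_e^+>3\hat p_e^-+3s$, set $\sigma_e=-1$ if $\hat p_e^->3\hat p_e^++3s$, and set $\sigma_e=0$ otherwise. By (a), $\sigma_e=1$ implies $p_e^+\ge2p_e^-$, and symmetrically for $\sigma_e=-1$. So $\sigma_eg_e\ge(p_e^++p_e^-)/3$ on $A$. For a light element, (a) and Lemma~\ref{lem:defects}(b) give
\[
 \max(p_e^+,p_e^-)\le4\min(p_e^+,p_e^-)+4s\le4\sqrt{2sq_e}+4s .
\]
Since $\sum q_e\le r$ and $s\le r/n$, it follows that
\begin{equation}\label{eq:light}
 \sum_{e\notin A}(p_e^++p_e^-)=O(\sqrt{snr}),\qquad
 \sum_{e\notin A}(p_e^++p_e^-+s)^2=O(sr).
\end{equation}
This proves (b).

By Lemma~\ref{lem:defects}(c), the second derivative of $v\mapsto\Gamma(\theta-v\eta\sigma,s)$ on $[0,1]$ is at most $12\e\eta^2\ell\le\eta\ell$. Its derivative at zero is $-\eta\ell$, which proves (c).

For (d), let $\hat g_e$ be the average of $D_e$ along one more fresh trajectory, of length $1/s$, for each light $e$. By \eqref{eq:average} and Lemma~\ref{lem:defects}(a), $\E\hat g_e^2=O((p_e^++p_e^-+s)^2)$. Now apply \eqref{eq:light}.
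\end{proof}

\section{Faster Field Refinement}\label{sec:refine}

In this section we prove Theorem~\ref{thm:refine}. Fix $s=s_G$ and write $\Gamma(\theta)=\Gamma(\theta,s)$. Note that $s\le1/n$ and $snr=G/\Lambda^2$. Set
\[
 R=\Lambda G,\qquad \tau=\frac{\eta}{8R},\qquad N=\frac\Lambda\tau=320\Lambda^2G,\qquad\alpha=\Lambda n .
\]
Let $\Pi$ clip each coordinate to the box $\{\theta:\|\theta-\theta_0\|_\infty\le R\}$.

\paragraph{The procedure.}
Start with $x_1=y_0=\zeta_1=\theta_0$. In iteration $j$ we hold a seed for $\pi_{x_j,s}$. Apply Lemma~\ref{lem:heavy} to obtain $\hat p_e^\pm$, $\sigma_j$ and $\hat g_j$, and set
\[
 y_j=x_j-\eta\sigma_j,\qquad
 \zeta_{j+1}=\Pi(\zeta_j-\alpha\hat g_j),\qquad
 x_{j+1}=(1-\tau)y_j+\tau\zeta_{j+1}.
\]
Move the seed to $x_{j+1}$ by Corollary~\ref{cor:short}, using $m_j=\lceil(1+\sum_e\hat p_e^+)/\sqrt G\rceil$ pieces. Stop at an index $j$ chosen in advance uniformly from $\{1,\dots,N\}$, and return $x_j$ with its seed. In the analysis we let all $N$ iterations run.

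By induction, $x_j$ and $y_j$ stay within $\ell_\infty$-distance $R+\eta/\tau=9R$ of $\theta_0$. Hence $\|x_{j+1}-x_j\|_\infty\le\eta+10R\tau\le1/4$, and each move is short.

Write $g_j=\nabla\Gamma(x_j)$ and $\ell_j=\ip{g_j}{\sigma_j}$, and let $d_j$ be the mean of $J$ under $\pi_{x_j,s}$. By Lemma~\ref{lem:heavy}(b),
\begin{equation}\label{eq:dj}
 \|g_j\|_1\le2d_j=O(\sqrt G+\ell_j).
\end{equation}

\subsection{Convergence}

We first show that good fields exist inside the box.

\begin{lemma}\label{lem:near}
There is $\theta^*$ with $\|\theta^*-\theta_0\|_\infty\le R$ and $\Gamma(\theta^*)\le7G/\Lambda$.
\end{lemma}

\begin{proof}
Let $\theta^*$ minimize $\Gamma(\theta,s_1)+\|\theta-\theta_0\|_\infty/\Lambda$. A minimizer exists because $\Gamma\ge0$. Comparing with $\theta_0$ gives $\|\theta^*-\theta_0\|_\infty\le\Lambda\Gamma(\theta_0,s_1)\le R$. Optimality gives $\|\nabla_\theta\Gamma(\theta^*,s_1)\|_1\le1/\Lambda$. By Lemma~\ref{lem:defects}(b), $\E J\le2/\Lambda$ under $\pi_{\theta^*,s_1}$. Therefore
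\[
 \Gamma(\theta^*,s_1)\le-\log(1-2/\Lambda)\le4/\Lambda .
\]
Now apply Lemma~\ref{lem:defects}(d) with $s/s_1=G$.
\end{proof}

\begin{lemma}\label{lem:conv}
We have $\E\sum_{j=1}^N\ell_j=O(G)$ and $\E\,\frac1N\sum_{j=1}^N\Gamma(x_j)=O(G/\Lambda)$.
\end{lemma}

\begin{proof}
Apply the tangent inequality at $x_j=(1-\tau)y_{j-1}+\tau\zeta_j$ to the points $y_{j-1}$ and $\theta^*$. This gives
\[
 \Gamma(x_j)\le(1-\tau)\Gamma(y_{j-1})+\tau\Gamma(\theta^*)+\tau\ip{g_j}{\zeta_j-\theta^*}.
\]
The heavy coordinates contribute at most $2R\tau\ell_j=\eta\ell_j/4$ to the last term. Let $\xi_j$ be the contribution of the light coordinates to $\ip{g_j}{\zeta_j-\theta^*}$. By Lemma~\ref{lem:heavy}(c),
\[
 \Gamma(y_j)+\frac\eta4\ell_j\le(1-\tau)\Gamma(y_{j-1})+\tau\Gamma(\theta^*)+\tau\xi_j .
\]
Summing over $j$, and using $0\le\Gamma(y_N)$ and $\Gamma(y_0)\le G$, gives
\begin{equation}\label{eq:sum}
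 \tau\sum_{j=1}^N\Gamma(y_j)+\frac\eta4\sum_{j=1}^N\ell_j\le G+\tau N\,\Gamma(\theta^*)+\tau\sum_{j=1}^N\xi_j .
\end{equation}

Clipping does not increase the Euclidean distance to $\theta^*$, so
\[
 2\alpha\ip{\hat g_j}{\zeta_j-\theta^*}\le\|\zeta_j-\theta^*\|_2^2-\|\zeta_{j+1}-\theta^*\|_2^2+\alpha^2\|\hat g_j\|_2^2 .
\]
Lemma~\ref{lem:heavy}(d) now gives
\[
 \E\sum_j\xi_j\le\frac{nR^2}{2\alpha}+O(\alpha Nsr)=O(\Lambda G^2).
\]
Since $\tau=1/(320\Lambda G)$ and $\tau N=\Lambda$, the right side of \eqref{eq:sum} has expectation $O(G)$. Finally, $\Gamma(x_j)\le\Gamma(y_j)+\eta\ell_j$ by convexity, and both claims follow.
\end{proof}

\subsection{Consecutive Distributions Are Close}

Corollary~\ref{cor:short} bounds the divergence of one step by $O(d_j)$, which may be about $\sqrt G$. The iterates change direction slowly, and this gives a much better bound on average. Put
\[
 \Delta_j=\Div(\pi_{x_j,s},\pi_{x_{j+1},s})=\ip{g_{j+1}-g_j}{x_{j+1}-x_j}.
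\]

\begin{lemma}\label{lem:div}
We have $\E\sum_{j<N}\Delta_j=O(\Lambda G)$.
\end{lemma}

\begin{proof}
We sum by parts. The step can be written in two ways:
\[
 x_{j+1}-x_j=\frac{\tau}{1-\tau}(\zeta_{j+1}-x_{j+1})-\eta\sigma_j
 =\tau(\zeta_{j+1}-x_j)-(1-\tau)\eta\sigma_j .
\]
Pair the first expression with $g_{j+1}$ and the second with $g_j$. With $P_j=\tau\ip{g_j}{\zeta_j-x_j}$, this gives
\[
 \Delta_j=\frac{P_{j+1}}{1-\tau}-P_j+(1-\tau)\eta\ell_j-\eta\ip{g_{j+1}}{\sigma_j}-\tau\ip{g_j}{\zeta_{j+1}-\zeta_j}.
\]

Let $A$ be the heavy set in iteration $j$. By Lemmas~\ref{lem:defects}(c) and~\ref{lem:heavy}(b),
\[
 |\ip{g_{j+1}}{\sigma_j}|\le\E_{\pi_{x_{j+1},s}}N_A\le4\Delta_j+9\ell_j .
\]
Since $4\eta=1/10$, the multiple of $\Delta_j$ can be absorbed on the left side.

The vector $\zeta_{j+1}-\zeta_j$ is supported on light elements, and its norm is at most $\alpha\|\hat g_j\|_2$. By \eqref{eq:light} and Lemma~\ref{lem:heavy}(d), the terms $\tau|\ip{g_j}{\zeta_{j+1}-\zeta_j}|$ have expected sum $O(N\tau\alpha sr)=O(G)$.

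Finally, $P_1=0$ and $|P_j|\le10R\tau\|g_j\|_1\le d_j$. The terms involving $P$ therefore sum to at most $d_N+2\tau\sum_jd_j$. By \eqref{eq:dj} and Lemma~\ref{lem:conv}, this has expectation $O(\Lambda\sqrt G+G)$. The terms $\ell_j$ also have expected sum $O(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:refine}]
Apply Markov's inequality to Lemmas~\ref{lem:conv} and~\ref{lem:div}. With probability $1-O(1/\Lambda)$, the returned point has excess at most $G/2$, and also
\[
 \sum_j\ell_j\le\Lambda G,\qquad\sum_j\Delta_j\le\Lambda^2G .
\]
Since $ns\le1$, we have $\mathsf c(\pi_{x_j,s})=O((1+d_j)/s)$. For the same reason, Lemma~\ref{lem:heavy}(a) gives $m_j=\Theta(1+d_j/\sqrt G)$. Iteration $j$ therefore costs
\[
 \tO\Bigl(\Bigl(m_j+\frac{\Delta_j}{m_j}\Bigr)\frac{1+d_j}{s}\Bigr)
 =\frac1s\,\tO\Bigl(\sqrt G+\frac{\ell_j^2}{\sqrt G}+\sqrt G\,\Delta_j\Bigr),
\]
where we used \eqref{eq:dj}. We have $N=\tO(G)$ and $\sum\ell_j^2\le(\Lambda G)^2$. The total is thus $\tO(G^{3/2}/s)=\tO(nr\sqrt G)$.
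\end{proof}

\section{The Telescoping Estimator}\label{sec:count}

We now prove Theorem~\ref{thm:count}. The probability $\pi_{\theta,s_1}(J=0)=Z/Z(\theta,s_1)$ is at least $\e^{-1/2}$. We estimate it from $O(\eps^{-2})$ fresh samples, at cost $\tO(nr\eps^{-2})$. To estimate $Z(\theta,s_1)$, we follow a path of $O(\log n)$ segments to a model whose total weight is easy to find.

\paragraph{One segment.}
Let $\pi_v\propto\pi\e^{vX}$, and suppose these are uniform models for $v\in[0,1]$. Suppose also that we know $V\ge1$ with $\Var_{\pi_v}X\le V$ for $v\in[0,2]$. Split $[0,1]$ into $m=\lceil\sqrt V\rceil$ equal pieces. By \eqref{eq:div}, each piece has divergence at most $1$, so Lemma~\ref{lem:move} carries the seed across it.

The ratio of total weights across the piece starting at $v$ is $\E_{\pi_v}\e^{X/m}$. The second derivative of $\log\E_\pi\e^{vX}$ is $\Var_{\pi_v}X$, so
\[
 \frac{\E_{\pi_v}\e^{2X/m}}{(\E_{\pi_v}\e^{X/m})^2}\le\e^{V/m^2}\le\e .
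\]
We average over $Cm\eps^{-2}\log n$ fresh samples in each piece. The product of these averages is an unbiased estimate of the ratio across the segment, with relative variance $O(\eps^2/(C\log n))$. Its cost is
\begin{equation}\label{eq:segment}
 \tO\Bigl(V\eps^{-2}\max_{0\le v\le1}\mathsf c(\pi_v)\Bigr).
\end{equation}

\paragraph{Raising $s$ to $1/4$.}
We adjust the fields along the way, so that defects stay rare. Let $\gamma=1/1000$, and repeat the following two steps until $s=1/4$.
\begin{enumerate}
\item If $s\le r/n$, apply Lemma~\ref{lem:heavy} and replace $\theta$ by $\theta-\eta\sigma$.
\item Replace $s$ by $\min(\e^\gamma s,1/4)$.
\end{enumerate}
There are $O(\log n)$ rounds. We claim that $\E J=O(1+\sqrt{snr})$ throughout.

Consider a round that starts with $s\le r/n$ and $\E J=d$. The first step lowers the excess by at least $\ell/80$. By Lemma~\ref{lem:defects}(c), $\E J\le\e^2d$ during the round. Since $\partial\Gamma/\partial\log s=\E J$, the second step raises the excess by at most
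\[
 8\gamma d\le12\gamma\ell+O(\sqrt{snr}).
\]
As $12\gamma<1/80$, the net increase is $O(\sqrt{snr})$. These increases form a geometric series, so the excess stays $O(1+\sqrt{snr})$. The claim then follows from Lemma~\ref{lem:defects}(d). Once $s>r/n$, it holds simply because $J\le r$.

Each step is a segment for which $2X$ is a short tilt. By Lemma~\ref{lem:defects}(c), we may take $V=O(1+\min(r,\sqrt{snr}))$. The cost \eqref{eq:segment} is then
\[
 \tO\bigl(\eps^{-2}(V^2/s+Vn)\bigr)=\tO(nr\eps^{-2}),
\]
where we used $1/s\le\Lambda^2nr$.

\paragraph{The last segment.}
Let $\theta$ be the fields reached at $s=1/4$. Use the greedy algorithm to find a base $S_0$ of $M_1$ of maximum $\theta$-weight and a base $T_0$ of $M_2$ of minimum $\theta$-weight. Let $w_0$ be the weight of $(S_0,T_0)$ in $Z(\theta,1/4)$, and put
\[
 H=|S\setminus S_0|+|T\setminus T_0|,\qquad X=-H\log(16nr).
\]
Tilting by $X$ changes only the parameters $a_e$ and $b_e$, so every $\pi_v$ is uniform. Also $\mathsf c(\pi_v)=O(n)$.

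A move of $\cL^+$ changes $H$ by at most one. A move that decreases $H$ either changes $S$ or adds an element of $T_0$ to $T$, so such moves have total rate at most $2r$. By reversibility, $\cE(H)\le2r$. The spectral gap then gives $\Var_{\pi_v}H\le8r$ for every $v$. We may therefore take $V=\tO(r)$, and this segment also costs $\tO(nr\eps^{-2})$.

At most $(2nr)^h$ pairs have $H=h$. Each has weight at most $4^hw_0$ before the tilt, because its value of $J$ is within $h$ of the value at $(S_0,T_0)$. After the tilt, the total weight is at most $w_0\sum_h2^{-h}=2w_0$. This total equals $w_0/\pi_1(H=0)$, and $\pi_1(H=0)\ge1/2$. We estimate that probability from $O(\eps^{-2})$ fresh samples.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
The number $Z$ is determined by $w_0$, the two probabilities above, and the $O(\log n)$ segment ratios. Given the path, the estimates of the ratios are independent and unbiased, so their product has relative variance $O(\eps^2/C)$. For large constants, Chebyshev's inequality shows that the combined estimate is within a factor $1\pm\eps$ of $Z$ with probability at least $9/10$. The total cost is $\tO(nr\eps^{-2})$.
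\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:per}]
Test for a perfect matching in time $O(m\sqrt k)$. If there is one, run the algorithm on the row and column partition matroids, with $n=m$ and $r=k$. An exchange either chooses between two entries, or chooses a weighted entry of one row or column. With prefix-sum tables and a list of the current defects, simulating one ring takes $O(\log m)$ operations. The $O(m)$ overhead of each trajectory is covered by the term $n$ in $\mathsf c(\pi)$.

The tables are rebuilt, in $O(m)$ operations, whenever the parameters change. A successful phase makes $\sum_jm_j=\tO(G)$ such changes, and the rest of the algorithm makes $\tO(\sqrt k)$. Rebuilding therefore takes $\tO(mk)$ operations in all.
\end{proof}

\end{document}
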